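\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Instantaneous blow-up for NSE in high dimensions]{Instantaneous blow-up from smooth finite-energy data for the Navier--Stokes equations in five and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the unforced Navier--Stokes equations in $\bR^d$, $d\ge5$, we construct a smooth initial velocity of arbitrarily small energy for which every Leray--Hopf solution is unbounded near each point of a line at the initial time. Near these points the velocity is not in $L_3$ and the pressure is not in $L_{3/2}$, so no Leray--Hopf solution is suitable. This behavior is generic among axisymmetric finite-energy data.
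\end{abstract}

\subjclass{35Q30, 35B44, 76D03, 76D17}
\keywords{Navier--Stokes equations, suitable weak solutions, blow-up, vortex rings}
\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the incompressible Navier--Stokes equations in $\bR^d$, with viscosity one and no force:
\begin{equation}\label{ns}
u_t+u\cdot\nabla u-\Delta u+\nabla p=0,\qquad \nabla\cdot u=0,\qquad u(0)=u_0 .
\end{equation}

A \emph{Leray--Hopf solution} on $[0,T_0)$ is a weak solution of \eqref{ns} which is weakly continuous in $L_2$ and satisfies
\[
\|u(t)\|_{L_2}^2+2\int_0^t\|\nabla u\|_{L_2}^2\le\|u_0\|_{L_2}^2,\qquad 0\le t<T_0 .
\]
Such solutions exist for all divergence-free $u_0\in L_2$, in every dimension \cite{Leray,Hopf}. As in \cite{Lin,DG}, we call $(u,p)$ \emph{suitable} in a cylinder $Q=\Omega\times(0,T_0)$ if it is a weak solution of finite energy there, $p\in L_{3/2}(Q)$, and
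\begin{equation}\label{lei}
\partial_t|u|^2+\nabla\cdot\big((|u|^2+2p)u\big)+2|\nabla u|^2\le\Delta|u|^2
\end{equation}
in the sense of distributions.

We show that for $d\ge5$ a smooth datum of finite energy need not have a Leray--Hopf solution that is classical, or even suitable, on any time interval.

In three dimensions, suitable solutions exist for all finite-energy data, and their singular set has zero one-dimensional parabolic measure. This is the theorem of Caffarelli, Kohn and Nirenberg \cite{CKN}, which followed work of Scheffer \cite{Scheffer}; see also Lin \cite{Lin}. Dong and Gu \cite{DG} proved the four-dimensional counterpart of the regularity statement, and Wu \cite{Wu} constructed four-dimensional solutions which obey \eqref{lei} up to concentration measures. Dong and Gu asked whether such a theory exists for $d\ge5$. They pointed out the obstacle: the energy controls $u$ only in $L_{2(d+2)/d}$, which does not bound the cubic flux in \eqref{lei}. It was conceivable that this reflects a weakness of the estimates. For the stationary problem, for instance, regular solutions are now known to exist in all dimensions \cite{WY}.

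A related question is whether a smooth datum produces a smooth flow, at least locally and for a short time. In $\bR^3$ it does: Jia and \v Sver\'ak \cite{JS} proved that a local Leray solution is regular near every point of the initial slice around which the datum is smooth. Tao \cite{Tao} found smooth finite-energy data in $\bR^3$ whose pressure lacks some time derivatives at $t=0$. He conjectured that, apart from this defect, all smooth finite-energy data have classical solutions, and he showed that this conjecture is equivalent to global well-posedness in $H^1$. Finite-time blow-up with a smooth force was obtained recently in \cite{OpenAI}; see also \cite{LR}. Without force, Cheskidov, Dai and Palasek \cite{CDP} constructed solutions that blow up instantaneously. Theirs coexist with a classical solution and are not Leray--Hopf solutions.

We now state our results. Write $x=(x',z)\in\bR^{d-1}\times\bR$, call $\{x'=0\}$ \emph{the axis}, and put $Q(x_0,\rho)=B(x_0,\rho)\times(0,\rho^2)$.

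\begin{theorem}\label{th1}
Let $d\ge5$ and $\delta>0$. There is a divergence-free $u_0\in C^\infty(\bR^d)$ with $\|u_0\|_{L_2}\le\delta$ and the following property. For every Leray--Hopf solution $u$ of \eqref{ns} on $[0,T_0)$, every $x_0$ on the axis, and every $\rho\in(0,\sqrt{T_0})$,
\[
\int_{Q(x_0,\rho)}|u|^3\,dx\,dt=\infty ,
\]
and there is no $p\in L_{3/2}(Q(x_0,\rho))$ with which $u$ solves the equations in $Q(x_0,\rho)$.
\end{theorem}

Let $\cH$ be the space of divergence-free fields in $L_2(\bR^d)$ which are equivariant under all orthogonal transformations of $x'$. We call such fields \emph{axisymmetric}; they have no swirl.

\begin{theorem}\label{th2}
Let $d\ge5$. The set of $u_0\in\cH$ with the property in Theorem \ref{th1} contains a dense $G_\delta$ subset of $\cH$.
\end{theorem}

\begin{theorem}\label{th3}
Let $d\ge5$. There is a divergence-free $u_0\in C^\infty(\bR^d)$, which belongs to $H^\mu$ for all $0\le\mu<(d-4)/2$ and to $L_q$ for all $2\le q<d/2$, such that every Leray--Hopf solution of \eqref{ns} is essentially unbounded in $Q(x_0,\rho)$ for every $x_0$ on the axis and every small $\rho>0$.
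\end{theorem}

No symmetry is assumed of the solutions. Theorem \ref{th1} shows that the obstacle noted in \cite{DG} is real: the cubic term can be infinite. The range of dimensions in Theorems \ref{th1} and \ref{th2} is optimal, since Leray--Hopf solutions are locally in $L_3$ up to $t=0$ when $d\le4$. The theorems also show that, for $d\ge5$, the analogue of the result of \cite{JS} is false, and so is the analogue of Tao's conjecture among solutions that obey the energy inequality. For $d\ge7$ this happens with data in $H^1$. To our knowledge, these are the first smooth finite-energy data for which the unforced equations in $\bR^d$ have no locally bounded Leray--Hopf solution.

The mechanism is the self-propulsion of vortex rings. Up to logarithms, a ring of radius $R$ and circulation $\Gamma$ has energy $\Gamma^2R^{d-2}$, speed $\Gamma/R$, and viscous lifetime $R^2$. It should therefore travel a distance $\Gamma R$. One can have $\Gamma R\to\infty$ and $\Gamma^2R^{d-2}\to0$ at the same time exactly when $d\ge5$. Our datum is a sequence of such rings, placed farther and farther away, and the solution receives them at times tending to zero.

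The work lies in proving that a thin ring survives almost up to its diffusion time, uniformly in $\Gamma$, while it crosses another flow. We follow the strategy of Gallay and \v Sver\'ak \cite{GS2} for rings in $\bR^3$, which combines an approximate solution with Arnold's energy functional \cite{GS1}. Expansions of this kind go back to Gallay \cite{Gallay}, and were carried to all orders for a planar dipole by Dolce and Gallay \cite{DoG}. Here we use coordinates in which the impulse is a linear moment, and we control the vorticity outside the core by an exponential weight. Two further ideas are borrowed. Fast concentrated blobs appear in counterexamples of Albritton and Dong \cite{AD} for passive scalars with a prescribed drift, and Tao \cite{Tao} built smooth data from rough pieces sent to infinity.

We should be plain about what is not proved. The singular points lie on the slice $t=0$. The data are smooth but unbounded at spatial infinity, as they must be, since bounded data have classical solutions for a short time. We do not obtain blow-up from Schwartz data, and we do not decide whether suitable solutions always exist for $d=4$.

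Section \ref{s2} sets up the coordinates and collects some known facts. The proof, in Section \ref{s3}, has three steps. We first construct an approximate ring to arbitrary order. We then show that a true solution follows it. Finally we superpose infinitely many rings.

\section{Notation and Settings}\label{s2}

Put $k=d-2$ and $r=|x'|$. An axisymmetric field has the form $u=u_re_r+u_ze_z$. The antisymmetric matrix $\curl u=(\partial_ju_i-\partial_iu_j)$ is then determined by the scalar vorticity $\omega=\partial_zu_r-\partial_ru_z$. We call $u\in\cH$ \emph{admissible} if $\omega\in C_0^\infty(\{r>0\})$. Admissible fields belong to every $H^j$. They are dense in $\cH$: approximate by axisymmetric test fields, and cut off the stream function near the axis.

The stream function is defined by $(u_r,u_z)=r^{-k}(-\psi_z,\psi_r)$, with $\psi=0$ on the axis. The function $r^{-k/2}\psi$ solves $(-\partial_r^2-\partial_z^2+\frac{k(k+2)}{4r^2})(r^{-k/2}\psi)=r^{k/2}\omega$. Hence
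\begin{equation}\label{green}
\psi(r,z)=\int\frac{(r\tilde r)^{k/2}}{2\pi}\,\mathsf Q_{k/2}\Big(1+\frac{D^2}{2r\tilde r}\Big)\omega(\tilde r,\tilde z)\,d\tilde r\,d\tilde z ,
\end{equation}
where $D^2=(r-\tilde r)^2+(z-\tilde z)^2$ and $\mathsf Q_{k/2}$ is the Legendre function of the second kind. Near $y=0$, $\mathsf Q_{k/2}(1+y)=-\frac12q_1(y)\log y+q_2(y)$, with $q_1,q_2$ analytic and $q_1(0)=1$. Integrating the Biot--Savart kernel of $\bR^d$ over spheres also gives
\begin{equation}\label{bs}
|u|\le N\int\frac{|\omega|}{D}\,d\tilde r\,d\tilde z,\qquad
\|u\|_{C^j}\le N\big(\|\curl u\|_{C^j}+\|\omega\|_{L_1(dr\,dz)}\big).
\end{equation}

For a smooth axisymmetric divergence-free drift $v$, the linear vorticity equation is
\begin{equation}\label{vort}
\omega_t+(v_r\omega)_r+(v_z\omega)_z=\omega_{rr}+(k\omega/r)_r+\omega_{zz}.
\end{equation}
It preserves nonnegativity. If $\omega\ge0$, and $\Phi\ge0$ is smooth, bounded, and constant near the axis, then
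\begin{equation}\label{wt}
\frac d{dt}\int\Phi\omega\,dr\,dz\le\int\omega\Big(\Phi_t+v\cdot\nabla\Phi+\Phi_{rr}-\frac kr\Phi_r+\Phi_{zz}\Big)dr\,dz ,
\end{equation}
because the boundary term on the axis is $-(k+1)\int\Phi\,\omega_r(0,z)\,dz\le0$.

\subsection*{Parameters}
Fix $\gamma,\kappa>0$ with
\begin{equation}\label{par}
\gamma>\frac2{d-2},\qquad \gamma+6\kappa\le1 .
\end{equation}
This is possible precisely when $d\ge5$. The ring will have circulation $1/\nu$, where $\nu\to0$. Its radius is $R$ and its core has size $R\epsilon$, where
\[
R=\nu^\gamma,\quad\epsilon=\nu^\kappa,\quad\Lambda=\log\frac1\epsilon,\quad T=\frac1{R\epsilon^2},\quad\eta=\frac{\epsilon^3}{T^2}.
\]
By \eqref{par},
\begin{equation}\label{rel}
\nu T\le\epsilon^4,\qquad \nu R^2\epsilon\le\eta,\qquad\nu^3\le\eta,\qquad \nu\le R\epsilon .
\end{equation}
Constants $N$ do not depend on $\nu$. The letter $P$ stands for any quantity of the form $N\Lambda^N$. A quantity is \emph{negligible} if it is $O(\nu^n)$ for every $n$.

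\subsection*{Core variables}
Given a function $Z(t)$, define $X=(X_1,X_2)$, $\tau$ and $s$ by
\[
(r/R)^{k+1}=1+(k+1)\epsilon X_1,\quad z=Z(t)+R\epsilon X_2,\quad t=\nu R^2\epsilon^2\tau,\quad s=1+\nu\tau .
\]
The interval $0\le t\le\nu R$ corresponds to $0\le\tau\le T$, and on it $s-1\le\epsilon^4$. We rescale vorticity and stream function by $\omega\,dr\,dz=\nu^{-1}\Xi\,dX$ and $\psi=\nu^{-1}R^k\Psi$. With $a=(r/R)^{2k}$, this gives
\begin{equation}\label{vel}
\nu R\epsilon\,(u_r,u_z)=(-a^{-1/2}\partial_2\Psi,\ \partial_1\Psi),\qquad
a\partial_1^2\Psi+\partial_2^2\Psi=-a\Xi .
\end{equation}
If the drift $v$ has rescaled stream function $\Psi_v$, then \eqref{vort} becomes
\begin{equation}\label{core}
\partial_\tau\Xi+\{\Psi_v-\sigma X_1,\Xi\}=\nu L\Xi,\qquad \sigma=\nu R\epsilon\,\dot Z .
\end{equation}
Here $\{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g$ and $L\Xi=\partial_1^2(a\Xi)+\partial_2^2\Xi$. We write $B_\rho=\{|X|<\rho\}$.

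To work on all of $\bR^2$, fix an even cutoff $\chi_*$ of small support which equals one near zero. Replace $a$ by $1+\chi_*(\epsilon X_1)(a-1)$. Let $\cK(X,X')$ be the rescaled kernel in \eqref{green}, multiplied by $\chi_*(\epsilon X_1)\chi_*(\epsilon X_1')\chi_*(\epsilon X_2-\epsilon X_2')$. These changes have no effect in $B_{4\Lambda}$. The kernel $\cK$ is symmetric, and it depends on $X_2,X_2'$ only through $|X_2-X_2'|$. By \eqref{green},
\begin{equation}\label{ker}
\cK(X,X-\xi)=\Phi_1\cdot\big(\Lambda-\tfrac12\log(m\xi_1^2+\xi_2^2)\big)+\Phi_2 .
\end{equation}
Here $\Phi_1,\Phi_2,m$ are fixed smooth functions of $(\epsilon X_1,\epsilon\xi)$, the $\Phi_i$ have compact support, $m$ is close to $m(0)=1$, and $\Phi_1=\frac1{2\pi}(r/R)^k$ when $\xi=0$ and $\epsilon X_1$ is small. Therefore
\begin{equation}\label{ker2}
\cK=\cK_0+c_\epsilon+\epsilon\cK_1,\qquad\cK_0=\frac1{2\pi}\log\frac1{|\xi|},
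\end{equation}
where $c_\epsilon=O(\Lambda)$ is a constant. The kernel $\cK_1$, and each of its $X$-derivatives at fixed $\xi$, is bounded by $N(1+|X|+|\xi|)(\Lambda+|\log|\xi||)$. In $B_{4\Lambda}$ we also have $|\nabla_X\cK|\le P/|\xi|$. We use the same letters for the integral operators.

Let $G=\frac1{4\pi s}e^{-|X|^2/4s}$. Let $\cP$ be the class of $\nu$-dependent smooth functions on $\bR^2\times[1,2]$, each of whose derivatives in $(X,s)$ is bounded by $N\Lambda^N(1+|X|)^N$ for some $N$. Put $\cS=G\cP$. The operators $\cK_0$ and $\cK_1$ map $\cS$ into $\cP$, and $a-1\in\epsilon\cP$.

Since $\int\Xi\,\partial_1\cK_0\Xi=0$, the quadratic form
\[
c[\Xi]=\int\Xi\,\partial_1\cK\Xi\,dX=\epsilon\int\Xi\,\partial_1\cK_1\Xi\,dX
\]
is small. It also equals $\frac12\iint(\partial_{X_1}+\partial_{X_1'})\cK\ \Xi(X)\Xi(X')$. So \eqref{ker} gives Kelvin's law:
\begin{equation}\label{kelvin}
c[\Xi]=\frac k{4\pi}\epsilon\Lambda+O(\epsilon)\qquad\text{for }\Xi\in G+\epsilon\cS .
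\end{equation}

\subsection*{Arnold's form}
The weight $W_s=4s^2(e^{|X|^2/4s}-1)/|X|^2$ satisfies $W_s\nabla G=\nabla\cK_0G$ and $1/W_s\in\cS$. Put
\[
\|\phi\|^2=\int W_1\phi^2,\qquad J(\phi)=\|\phi\|^2-\int\phi\,\cK_0\phi .
\]
Gallay and \v Sver\'ak \cite[Section 2]{GS1} proved that $J(\phi)\ge N^{-1}\|\phi\|^2$ whenever $\int\phi=0$ and $\int\phi\,X/|X|=0$. Adding a multiple of $\partial_iG(\cdot,1)$ to $\phi$ does not change $J$. It follows that, for all $\phi$ with $\|\phi\|<\infty$,
\begin{equation}\label{coer}
J(\phi)\ge N^{-1}\|\phi\|^2-N\Big|\int\phi\Big|^2-N\Big|\int X\phi\Big|^2 .
\end{equation}

\section{The proof}\label{s3}

\subsection{Step 1.}
We construct an approximate solution of \eqref{core}. At the Gaussian, the planar Euler equation linearizes to
\[
\cA\phi=\{\cK_0G,\phi\}+\{\cK_0\phi,G\}=-\frac G{2s}\,\partial_\theta(W_s\phi-\cK_0\phi),
\]
where $\theta$ is the polar angle. This operator kills radial functions and reverses parity in $X_2$. Call a function \emph{nonradial} if its average over each circle $|X|=\rho$ is zero.

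\begin{lemma}\label{inv}
Let $f\in\cS$ be nonradial with $\int Xf=0$. Then there is a unique nonradial $\phi\in\cS$ with $\int X\phi=0$ and $\cA\phi=f$.
\end{lemma}

\begin{proof}
Let $h$ be the nonradial solution of $\partial_\theta h=-2sf/G$. It is a weighted average of rotations of $-2sf/G$, so $h\in\cP$. The condition $\int Xf=0$ gives $\int h\nabla G=0$. We must solve $W_s\phi-\cK_0\phi=h$. The substitution $X\to\sqrt s\,X$ reduces this to the operator with $s=1$, with $s$ as a parameter in $h$.

By \eqref{coer} and the Lax--Milgram theorem, there is a unique nonradial $\phi$ with $\|\phi\|<\infty$ and $\int X\phi=0$ that satisfies the equation when tested against functions of the same kind. Both sides also vanish when tested against radial functions and against $\partial_iG$. So the equation holds, and $\phi=(h+\cK_0\phi)/W_1$. Since $\cK_0$ gains two derivatives, iterating this identity gives polynomial bounds on all derivatives of $\cK_0\phi$. The $s$-derivatives of $\phi$ solve the same problem with $h$ differentiated. Hence $\cK_0\phi\in\cP$ and $\phi\in\cS$.
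\end{proof}

\begin{lemma}\label{app}
For every $n\ge1$ there are $\Xi_e\in G+\epsilon\cS$, even in $X_2$, and $\Xi_o\in\epsilon\cS$, odd in $X_2$, with the following properties. The function $\bar\Xi=\Xi_e+\nu\Xi_o$ satisfies
\begin{equation}\label{norm}
\int\bar\Xi=1,\qquad\int X\bar\Xi=0 ,
\end{equation}
and with $\bar\Psi=\cK\bar\Xi-c[\bar\Xi]X_1$ we have
\[
\cR:=\nu(\partial_s-L)\bar\Xi+\{\bar\Psi,\bar\Xi\}\in\epsilon^n\cS .
\]
\end{lemma}

\begin{proof}
Put $\Psi_e=\cK\Xi_e-c[\bar\Xi]X_1$ and $\Psi_o=\cK\Xi_o$. Separating odd and even parts gives $\cR=\cR_o+\nu\cR_e$, where
\begin{align*}
\cR_o&=\{\Psi_e,\Xi_e\}+\nu^2\{\Psi_o,\Xi_o\}+\nu^2(\partial_s-L)\Xi_o,\\
\cR_e&=(\partial_s-L)\Xi_e+\{\Psi_e,\Xi_o\}+\{\Psi_o,\Xi_e\}.
\end{align*}
Under \eqref{norm}, $\cR$ has zero mass and zero first moments. Indeed, $\int X_1\cR=\int\bar\Xi\,\partial_2\cK\bar\Xi=0$ by the symmetries of $\cK$, and $\int X_2\cR=0$ by the definition of $c[\cdot]$. By parity, the same is true of $\cR_o$ and $\cR_e$.

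We arrange $\cR_o,\cR_e\in\epsilon^n\cS$ by induction. For $n=1$ take $\Xi_e=G$ and $\Xi_o=0$. Suppose the claim holds for $n$, and let $\cR_e^{\rm rad}$ be the circular average of $\cR_e$. Solve, in this order,
\begin{gather*}
\cA\phi_1=-\cR_o,\qquad(\partial_s-\Delta)\phi_2=-\cR_e^{\rm rad},\quad\phi_2|_{s=1}=0,\\
\cA\phi_3=-(\cR_e-\cR_e^{\rm rad})-(\partial_s-\Delta)\phi_1 .
\end{gather*}
Lemma \ref{inv} applies to the first and third equations; note that odd functions are nonradial. For the second, $\phi_2/G$ solves an equation with the Ornstein--Uhlenbeck operator $\partial_s-\Delta+s^{-1}X\cdot\nabla$, whose solution operator preserves $\cP$. Thus all $\phi_i$ lie in $\epsilon^n\cS$ and have zero mass and zero first moments. The functions $\phi_1,\phi_2$ are even, and $\phi_3$ is odd.

Add $\phi_1+\phi_2$ to $\Xi_e$ and $\phi_3$ to $\Xi_o$. This changes $\cR_o$ by $\cA\phi_1$ and $\cR_e$ by $(\partial_s-\Delta)(\phi_1+\phi_2)+\cA\phi_3$, up to further terms. Each further term contains some $\phi_i$ together with one of
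\[
\Xi_e-G,\quad\Xi_o,\quad\epsilon\cK_1,\quad a-1,\quad\nu^2,\quad\text{another }\phi_j .
\]
So it lies in $\epsilon^{n+1}\cS$.
\end{proof}

Fix $n\ge3/\kappa$ from now on, so that $\cR,\cR_o\in\nu^3\cS$. Next we adapt the weight $W_s$ to $\bar\Xi$.

\begin{lemma}\label{weight}
On $B_{4\Lambda}\times[1,1+\epsilon^4]$ there are smooth functions $Y(X,s)\in\bR^2$ and $W(X,s)>0$ such that each derivative of $Y-X$ is $O(\epsilon P)$, $W=(1+o(1))W_1$, each derivative of $\log W$ is $O(P)$, and
\begin{equation}\label{W}
|\{\bar\Psi,|Y|^2\}|+|\{\bar\Psi,\log W\}|+|W\nabla\bar\Xi-\nabla\bar\Psi|\le\nu P .
\end{equation}
\end{lemma}

\begin{proof}
In this proof the symbol $O$ also applies to all derivatives. On $B_{6\Lambda}$,
\[
H:=-4s\log(4\pi s\,\Xi_e)=|X|^2+O(\epsilon P).
\]
So $H$ has a unique minimum point $X_*=O(\epsilon P)$. Taylor's formula gives $H=H(X_*)+(X-X_*)\cdot M(X-X_*)$ with a symmetric matrix $M=I+O(\epsilon P)$. Put $Y=M^{1/2}(X-X_*)$. This is a change of coordinates in which $\Xi_e$ is a radial Gaussian.

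Since $\{\Psi_e,\Xi_e\}\in\nu^2\cS$, we have $\{\Psi_e,|Y|^2\}=O(\nu^2P)$. That is, the angular derivative of $\Psi_e$ in the coordinates $Y$ is $O(\nu^2P)$. Averaging over circles, we get
\[
\Psi_e=F(|Y|^2,s)+O(\nu^2P)\qquad\text{for }|Y|\le5\Lambda ,
\]
with $F$ smooth. Because $\nabla\Psi_e=\nabla\cK_0G+O(\epsilon P)$, the derivative of $F$ in its first variable is
\[
F'(y,s)=-\frac{1-e^{-y/4s}}{4\pi y}+O(\epsilon P),
\]
and the main term has size at least $1/P$. Put $W=-4sF'(|Y|^2,s)/\Xi_e$. Then $W$ is a function of $|Y|^2$ and $s$, and $W=W_s(1+O(\epsilon P))$. Moreover $W\nabla\Xi_e=\nabla\big(F(|Y|^2,s)\big)$. The terms $\nu\Xi_o$ and $\nu\Psi_o$ contribute $O(\nu P)$ to \eqref{W}, since $WG\le P$.
\end{proof}

\subsection{Step 2.}
Let $\chi_0$ be a radial cutoff equal to one in $B_\Lambda$ and supported in $B_{\Lambda+1}$, with derivatives bounded independently of $\nu$. Given $z_0\in\bR$, let $g$ be the admissible field whose rescaled vorticity, with $Z=z_0$, is $\chi_0\bar\Xi(\cdot,1)\ge0$. Then $\curl g$ is supported within distance $2R$ of $(0,z_0)$. The energy is a constant multiple of $\int\psi\omega\,dr\,dz$, so \eqref{ker2} gives
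\begin{equation}\label{g1}
\|g\|_{L_2}^2\le N\nu^{-2}R^{d-2}\Lambda .
\end{equation}
The curl of $\nu R\,g(R\,\cdot)$ has $C^j$ norm at most $N\epsilon^{-3-j}$ and is supported in a ball of radius two. Hence, for $q\ge2$ and $\mu\ge0$,
\begin{equation}\label{g2}
\|g\|_{L_q}\le N\nu^{-1}R^{d/q-1}\epsilon^{-3},\qquad\|g\|_{H^\mu}\le N\nu^{-1}R^{d/2-1-\mu}\epsilon^{-3-\mu}.
\end{equation}
Let $U=(-\partial_2,\partial_1)\cK_0G(\cdot,1)$ be the velocity of the Lamb--Oseen vortex.

\begin{proposition}\label{ring}
Let $b_0$ be admissible. For all small $\nu$, the problem \eqref{ns} with datum $b_0+g$ has a solution $v$ which belongs to $C([0,\nu R];H^j)$ for all $j$. There is a $C^1$ function $Z$ with $Z(0)=z_0$ such that, as $\nu\to0$, uniformly for $0\le t\le\nu R$,
\begin{equation}\label{concl}
\dot Z=\Big(\frac k{4\pi}+o(1)\Big)\frac\Lambda{\nu R},\qquad
\nu R\epsilon\,(v_r,v_z)=U(X)+o(1)\quad\text{in }B_1 .
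\end{equation}
\end{proposition}

\begin{proof}
Constants may depend on $b_0$. The local smooth solution $v$ is axisymmetric, and it continues as long as it stays bounded. Write $v=w+b$, where $w$ and $b$ solve the linear equation
\begin{equation}\label{lin}
f_t-\Delta f+\mathbb P\big((\curl f)v\big)=0
\end{equation}
with data $g$ and $b_0$, and $\mathbb P$ is the Leray projection. The vorticities of $w$ and $b$ both solve \eqref{vort}.

Let $\Xi\ge0$ and $\Psi$ be the rescaled vorticity and stream function of $w$, and let $\Theta$ be the rescaled stream function of $b$. Let $\chi$ be a cutoff like $\chi_0$, equal to one in $B_{3\Lambda}$ and supported in $B_{3\Lambda+1}$. Define $Z$ by $Z(0)=z_0$ and the ordinary differential equation
\begin{equation}\label{sigma}
\nu R\epsilon\,\dot Z=\sigma=\int\chi\,\Xi\,\partial_1(\Psi+\Theta)\,dX .
\end{equation}
Put
\[
\zeta=\chi(\Xi-\bar\Xi),\qquad V=\Psi+\Theta-\sigma X_1-\bar\Psi ,
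\]
so that $\partial_\tau\Xi+\{\bar\Psi+V,\Xi\}=\nu L\Xi$. We assume on a subinterval $[0,t_1]$ of $[0,\nu R]$ that
\begin{equation}\label{H}
\begin{gathered}
\|v\|_{L_\infty}\le\nu^{-3},\qquad\|b\|_{H^d}\le\|b_0\|_{H^d}+1,\\
\|\zeta\|\le1,\qquad\|\nabla V\|_{L_\infty(B_{4\Lambda})}\le\epsilon^2/T ,
\end{gathered}
\end{equation}
and we show that all four inequalities are then strict. They are strict at $t=0$. This follows from \eqref{V} and \eqref{alpha} below, because $\Xi(0)$ is supported in $B_{\Lambda+1}$ and $\zeta(0)$ is negligible. By continuity we can then take $t_1=\nu R$.

\smallskip\noindent\emph{(i) Crude bounds.}
The energy of $v$ is bounded, and $\|v\|_{L_\infty}\le\nu^{-3}$. Parabolic smoothing on time intervals of length $\nu^6/N$, together with \eqref{g2}, gives $\|v\|_{H^j}\le\nu^{-N_j}$ for all $j$. By \eqref{wt} with $\Phi=1$ we have $\int\Xi\le N$, and so $|\dot Z|\le N\nu^{-3}$.

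For $f=w$ or $b$, the matrix $\curl f$ solves a linear parabolic system in $\bR^d$ with principal part $\partial_t-\Delta$ and coefficients $v$, $\nabla v$. Fix a large $n_0$, and put $B'=B(x,\nu^{n_0})$. The local estimates for this system give
\begin{equation}\label{loc}
|\nabla^j\curl f(x,t)|\le\nu^{-N_j}\sup_{(t-\nu^{2n_0})_+\le t'\le t}\|\curl f(t')\|_{L_1(B')}.
\end{equation}
When $t\le\nu^{2n_0}$, one must add $\nu^{-N_j}\|\curl f(0)\|_{C^{j+2}(B')}$ on the right. The $L_1(B')$ norm is bounded by $N\int|\omega|\,dr\,dz$, taken over the projection of $B'$ to the $(r,z)$ half-plane. In particular $\|\zeta\|_{L_\infty}\le\nu^{-N}$.

\smallskip\noindent\emph{(ii) The vorticity of $w$ stays in the core.}
Take a smooth $h$ with values in $[0,1]$, equal to $0$ on $[0,2]$ and to $1$ on $[3,\infty)$. Put $\Phi=\exp\big(\epsilon^{-1}h(|Y|^2/\Lambda^2)\big)$ in $B_{4\Lambda}$, and $\Phi=e^{1/\epsilon}$ elsewhere. By \eqref{W}, \eqref{H} and \eqref{rel},
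\[
\partial_\tau\Phi+\{\bar\Psi+V,\Phi\}+\nu(a\partial_1^2+\partial_2^2)\Phi
\le P\Big(\frac\nu\epsilon+\frac\epsilon T+\frac\nu{\epsilon^2}\Big)\Phi\le\frac\Phi T .
\]
Since $\Phi=1$ on the support of $\Xi(0)$, the inequality \eqref{wt} gives
\[
\int_{|X|\ge2\Lambda}\Xi\,dX\le Ne^{-1/\epsilon}.
\]
During a time $\nu^{2n_0}$ the core moves much less than its own size. So by \eqref{loc}, each derivative of $\curl w$ is $O(e^{-1/(2\epsilon)})$ in the region $|X|\ge3\Lambda$. By \eqref{bs}, the velocity generated by $(1-\chi)\Xi$ is negligible in every $C^j$.

\smallskip\noindent\emph{(iii) The background.}
Choose $r_0>0$ so that $\curl b_0$ is supported in $\{r\ge4r_0\}$. The part $\chi\Xi$ of $\curl w$ is supported in $\{r\le2R\}$. Its norm in $L_1(\bR^d)$ is at most $N\nu^{-1}R^{d-2}\le N$. Together with (ii), this shows that $w$ and its derivatives up to order $d$ are bounded by $N$ on $\{r\ge r_0\}$.

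Write the vorticity of $b$ as a difference of two nonnegative solutions of \eqref{vort}, whose data are smooth and compactly supported in $\{r>3r_0\}$. Apply \eqref{wt} with $\Phi=\exp\big((\nu R)^{-1/2}(1-h(r/r_0))\big)$. The drift is bounded where $\Phi$ varies, so the growth rate is at most $N/(\nu R)$. Hence the mass of this vorticity in $\{r\le2r_0\}$ is at most $N\exp(-(\nu R)^{-1/2})$. By \eqref{loc}, $\curl b$ is negligible in $C^d(\{r\le\frac32r_0\})$.

Split $w$ by a cutoff supported in $\{r\ge r_0\}$ and equal to one for $r\ge\frac32r_0$. Using \eqref{H} and (i), we get $\|(\curl b)v\|_{H^{d-1}}\le N$. The energy estimate for \eqref{lin} now gives $\frac d{dt}\|b\|_{H^d}^2\le N$. Since $t_1\le\nu R$, the second inequality in \eqref{H} is strict.

\smallskip\noindent\emph{(iv) The equation for $\zeta$.}
We have $\|b\|_{C^1}\le N$, and $b_r=0$ on the axis. Put $\beta=\nu R\epsilon\,b_z(0,Z)$. Then \eqref{vel} and \eqref{rel} give $|\nabla(\Theta-\beta X_1)|\le N\eta$ in $B_{4\Lambda}$. Put $\varphi=\cK\zeta$ and $\alpha=\sigma-c[\bar\Xi]-\beta$. By (ii), and since $(1-\chi)\bar\Xi$ is negligible,
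\begin{equation}\label{V}
V=\varphi-\alpha X_1+V',\qquad|\nabla V'|\le N\eta\quad\text{in }B_{4\Lambda}.
\end{equation}
The bounds on $\cK$ give $\|\varphi\|_{L_\infty(B_{4\Lambda})}+\|\nabla\varphi\|_{L_2(B_{4\Lambda})}\le P\|\zeta\|$.

Now test the equation for $\Xi$ against $\chi$, $X_1\chi$ and $X_2\chi$. Terms containing $\nabla\chi$ are negligible by (ii). So $\int\chi\Xi-1$ is negligible. The derivative of $\int X_2\chi\Xi$ is negligible by \eqref{sigma}. The derivative of $\int X_1\chi\Xi$ is $O(\eta)$, because $\int\chi\Xi\,\partial_2\cK(\chi\Xi)=0$. With \eqref{norm} we obtain
\begin{equation}\label{mom}
\Big|\int\zeta\Big|+\Big|\int X\zeta\Big|\le N\eta T .
\end{equation}
Also \eqref{sigma} gives $\sigma=c[\chi\Xi]+\beta+O(\eta)$, whence
\begin{equation}\label{alpha}
|\alpha|\le P\|\zeta\|+N\eta .
\end{equation}

Subtracting the equation for $\bar\Xi$, we find
\begin{equation}\label{zeta}
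\partial_\tau\zeta+\{\bar\Psi+V,\zeta\}+\{V,\chi\bar\Xi\}=\nu L\zeta+f,\qquad\|f\|\le P\eta .
\end{equation}
Here $f$ consists of $-\chi\cR$ and of terms supported where $\nabla\chi\ne0$. These terms are negligible even with the weight. Indeed, in that region $W_1^{1/2}G\le Pe^{-\Lambda^2}$, and $W_1\le e^{3\Lambda^2}$, while $\Xi$ and $\nabla\Xi$ are $O(e^{-1/(2\epsilon)})$.

\smallskip\noindent\emph{(v) The energy estimate.}
Let $\cE=\int W\zeta^2-\int\zeta\varphi$. By Lemma \ref{weight}, \eqref{ker2}, \eqref{coer} and \eqref{mom},
\begin{equation}\label{low}
\cE\ge N^{-1}\|\zeta\|^2-P(\eta T)^2 ,
\end{equation}
and $\cE(0)$ is negligible. We have
\[
\tfrac12\cE'=\int\partial_\tau\zeta\,(W\zeta-\varphi)+O(\nu P\|\zeta\|^2).
\]
We insert \eqref{zeta} and \eqref{V}. By \eqref{W}, and since $W^{-1/2}$ is negligible where $\chi\neq1$,
\begin{equation}\label{W2}
|W\nabla(\chi\bar\Xi)-\nabla\bar\Psi|\le\nu PW^{1/2}\quad\text{on }\operatorname{supp}\chi .
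\end{equation}

The two main terms cancel. Integrating by parts,
\begin{multline*}
-\int\big(\{\bar\Psi,\zeta\}+\{\varphi,\chi\bar\Xi\}\big)(W\zeta-\varphi)\\
=\frac12\int\{\bar\Psi,W\}\zeta^2+\int\zeta\big(\{\varphi,\bar\Psi\}-W\{\varphi,\chi\bar\Xi\}\big),
\end{multline*}
and this is $O(\nu P\|\zeta\|^2)$ by \eqref{W} and \eqref{W2}.

The operator $\cK$ is symmetric and commutes with $\partial_2$. So the modulation term is
\[
\alpha\int\partial_2(\chi\bar\Xi)(W\zeta-\varphi)=\alpha\int\zeta\big(W\partial_2(\chi\bar\Xi)-\partial_2\cK(\chi\bar\Xi)\big).
\]
This is $O(\nu P|\alpha|\,\|\zeta\|)$ by \eqref{W2}, since $\partial_2\cK(\chi\bar\Xi)-\partial_2\bar\Psi$ is negligible.

After moving the derivative off $\zeta$, the term $\{V,\zeta\}$ contributes at most $P\|\nabla V\|_{L_\infty}\|\zeta\|^2$. The terms $\{V',\chi\bar\Xi\}$ and $f$ contribute at most $P\eta\|\zeta\|$. For the viscous term, integration by parts and \eqref{vel} give
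\[
\int W\zeta L\zeta\le P\|\zeta\|^2,\qquad-\int\varphi L\zeta=\int a\zeta^2\le N\|\zeta\|^2 .
\]

Altogether, by \eqref{rel}, \eqref{H} and \eqref{alpha},
\[
\cE'\le P\frac{\epsilon^2}T\|\zeta\|^2+P\eta\|\zeta\| .
\]
Integrate in $\tau$ and use \eqref{low}. Since $P\epsilon^2\to0$, we obtain
\begin{equation}\label{est}
\sup_\tau\|\zeta\|\le P\eta T=P\epsilon^3/T .
\end{equation}

\smallskip\noindent\emph{(vi) Conclusion.}
Interpolate \eqref{est} with $\|\zeta\|_{L_\infty}\le\nu^{-N}$. For a fixed $q>2$ close enough to $2$, this gives $\|\zeta\|_{L_q}\le\epsilon^{5/2}/T$. Hence $|\nabla\varphi|\le P\epsilon^{5/2}/T$ in $B_{4\Lambda}$. By \eqref{V} and \eqref{alpha}, the last inequality in \eqref{H} is strict, and by \eqref{est} so is the third. By \eqref{bs} and (ii),
\[
|w|\le N(\nu R\epsilon)^{-1}\big(\|\chi\Xi\|_{L_1}+\|\chi\Xi\|_{L_q}\big)+1\le P\nu^{-2},
\]
so the first is strict too. Thus \eqref{H} holds on $[0,\nu R]$.

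Finally, $\sigma=c[\bar\Xi]+\beta+\alpha=\frac k{4\pi}\epsilon\Lambda+O(\epsilon)$ by \eqref{kelvin}. Also $\nabla(\Psi+\Theta)=\nabla(\bar\Psi+V+\sigma X_1)$ tends to $\nabla\cK_0G(\cdot,1)$ uniformly in $B_1$. By \eqref{vel} and \eqref{sigma}, this proves \eqref{concl}.
\end{proof}

\subsection{Step 3.}
We first pass from the smooth solution $v$ to all Leray--Hopf solutions with nearby data. For these, the classical weak--strong estimate \cite{Serrin} holds in every dimension:
\begin{equation}\label{ws}
\|u(t)-v(t)\|_{L_2}\le\|u_0-v(0)\|_{L_2}\exp\int_0^t\|\nabla v\|_{L_\infty}.
\end{equation}

\begin{lemma}\label{open}
Let $b_0$ be admissible, let $j\ge1$, and construct $g$ with $z_0=-j-2$. For every small $\nu$ there is $\delta'>0$ with the following property. Let $u$ be a Leray--Hopf solution on $[0,j^{-2})$ with $\|u_0-b_0-g\|_{L_2}\le\delta'$. Let $x_0$ be on the axis with $|x_0|\le j$, and put $Q=Q(x_0,1/j)$. Then
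\begin{equation}\label{big}
\|u\|_{L_\infty(Q)}\ge\frac1{N\nu R\epsilon},\qquad\int_Q|u|^3\ge\frac{\nu^{-2}R^{d-2}}{Nj\epsilon\Lambda}.
\end{equation}
The second bound also holds for $\int_Q|p|^{3/2}$, whenever $p\in L_{3/2}(Q)$ is a pressure for $u$ in $Q$.
\end{lemma}

\begin{proof}
Let $v$ and $Z$ be given by Proposition \ref{ring}. Let $S_t\subset\bR^d$ be the solid ring $\{|X|\le1\}$. It lies within distance $2R$ of $(0,Z(t))$, and its volume is comparable to $R^d\epsilon^2$.

Fix a radial, nonincreasing, nonzero $\phi\in C_0^\infty(B_1)$, and regard $\phi_t=(R\epsilon)^2\phi(X)$ as a function on $\bR^d$. Its Hessian is $\nabla_X^2\phi$ in the $(r,z)$ directions, up to $O(\epsilon)$ in all entries. Since $U$ is tangent to circles,
\[
\int U\otimes U:\nabla^2\phi\,dX=\int|U|^2\,\frac{\phi'(|X|)}{|X|}\,dX<0 .
\]
So \eqref{concl} gives, for $0\le t\le\nu R$,
\[
\Big|\int v\otimes v:\nabla^2\phi_t\,dx\Big|\ge N^{-1}(\nu R\epsilon)^{-2}|S_t| .
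\]
By \eqref{ws}, the same bound holds for $u$, with $2N$ in place of $N$, once $\delta'$ is small enough. For almost every $t$ with $S_t\subset B(x_0,1/j)$, any pressure satisfies $\int p\,\Delta\phi_t=-\int u\otimes u:\nabla^2\phi_t$. For these $t$, H\"older's inequality gives
\begin{equation}\label{slice}
\min\Big(\int_{S_t}|u|^3\,dx,\ \int_{S_t}|p|^{3/2}\,dx\Big)\ge N^{-1}(\nu R\epsilon)^{-3}|S_t| .
\end{equation}

By \eqref{concl}, $Z$ increases by at least $\Lambda/N>2j+4$ during $[0,\nu R]$, and $\nu R<j^{-2}$. So $S_t\subset B(x_0,1/j)$ for a set of times of measure at least $\nu R/(Nj\Lambda)$. Now \eqref{big} and the bound for $p$ follow from \eqref{slice}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
Take
\[
\kappa=\frac1{20},\qquad\gamma=\frac{2+\kappa/2}{d-2}.
\]
Then \eqref{par} holds for all $d\ge5$, and $\nu^{-2}R^{d-2}=\epsilon^{1/2}$. As $\nu\to0$, \eqref{g1} gives $\|g\|_{L_2}^2\le N\epsilon^{1/2}\Lambda\to0$. The lower bound for the integrals in Lemma \ref{open} is $\epsilon^{-1/2}/(Nj\Lambda)$, which tends to infinity.

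Let $\mathcal U_j$ be the set of $u_0\in\cH$ such that
\[
\int_{Q(x_0,1/j)}|u|^3\ge j\quad\text{and}\quad\int_{Q(x_0,1/j)}|p|^{3/2}\ge j
\]
for all Leray--Hopf solutions on $[0,j^{-2})$, all pressures in $L_{3/2}(Q(x_0,1/j))$, and all $x_0$ on the axis with $|x_0|\le j$. Every element of $\bigcap_j\mathcal U_j$ has the property in Theorem \ref{th1}, since $Q(x_0,1/j)\subset Q(x_0,\rho)$ for large $j$. By Lemma \ref{open} and the density of admissible fields, the interior of $\mathcal U_j$ is dense in $\cH$. Baire's theorem gives Theorem \ref{th2}.

For Theorem \ref{th1} we choose $g_1,g_2,\dots$ inductively. Put $\delta_0=\delta$. Apply Lemma \ref{open} with $b_0=g_1+\dots+g_{j-1}$, which is admissible. Take $\nu$ so small that the new ring $g_j$ satisfies $\|g_j\|_{L_2}\le\delta_{j-1}/2$ and the lower bound exceeds $j$. We obtain $\delta_j\in(0,\delta_{j-1}/2]$ such that $\mathcal U_j$ contains the closed ball of radius $\delta_j$ about $g_1+\dots+g_j$.

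The sum $u_0=\sum_jg_j$ lies in all these balls, and $\|u_0\|_{L_2}\le\delta$. On any ball in $\bR^d$, all but finitely many $g_j$ are divergence free and curl free, hence harmonic. So the series, which converges in $L_2$, converges locally in $C^\infty$. Thus $u_0$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Take positive $\mu_j\uparrow(d-4)/2$ and $q_j\uparrow d/2$, with $q_j>2$. At the $j$-th step use $\gamma=1-6\kappa$, with $\kappa$ small depending on $j$. As $\kappa\to0$, the exponents of $\nu$ in \eqref{g2} tend to $d/q_j-2>0$ and $d/2-2-\mu_j>0$. So for small $\kappa$, and then small $\nu$, we have
\[
\|g_j\|_{L_{q_j}}+\|g_j\|_{H^{\mu_j}}\le2^{-j},
\]
and the first lower bound in \eqref{big} exceeds $j$. Choose the $g_j$ and $\delta_j$ inductively as above, with $\delta_0=1$. The sum $u_0=\sum_jg_j$ is smooth. By interpolation with $L_2$, it belongs to all the stated spaces. Every Leray--Hopf solution satisfies $\|u\|_{L_\infty(Q(x_0,1/j))}\ge j$ for each $x_0$ on the axis and all large $j$.
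\end{proof}

\end{document}
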